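\documentclass{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BN{\mathbb N}\def\BF{\mathbb F}
\def\cA{\mathcal A}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cD{\mathcal D}
\def\x{\mathbf x}\def\y{\mathbf y}\def\z{\zeta}\def\e{\epsilon}\def\s{\sigma}
\def\gr{\mathrm{gr}}\def\wt{\mathrm{wt}}\def\tr{\mathrm{tr}}
\def\Ferm{\mathrm{Ferm}}\def\Bos{\mathrm{Bos}}\def\sign{\mathrm{sign}}
\def\hf{\tfrac12}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{The colored Jones function as the inverse of a non-commutative Heegaard determinant}
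\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garoufalidis and Loebl wrote the colored Jones function of a knot in $S^3$ in terms of the inverse of a non-commutative determinant attached to a planar projection. We prove a formula of this kind for every knot in every rational homology sphere, starting from an arbitrary doubly pointed Heegaard diagram. The determinant is the signed sum of the Heegaard Floer generators, written in $q$-commuting variables. Its inverse is evaluated by means of the Maslov and Alexander gradings, and no correction factor appears. The trivial color gives the Ohtsuki series, and the commutative limit gives the Melvin-Morton-Rozansky formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Determinants and the colored Jones function}
The Alexander polynomial of a knot is a determinant, which can be read off from any Heegaard diagram. The colored Jones function is usually computed from a planar projection, together with a surgery link if the ambient manifold is not $S^3$.

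Garoufalidis and Loebl \cite{GL} showed that the colored Jones function also comes from a determinant. They lifted the Alexander matrix of a projection to a matrix with non-commuting entries and proved, using \cite{GLZ}, that an evaluation of its inverse determinant is the colored Jones function, up to an explicit power of $q$. Huynh and L\^e \cite{HuL} independently found such a formula for braid closures, and Martel and Willetts \cite{MW} extended it to generic highest weight and to the ADO polynomials. A determinant model for the Links-Gould invariant is given in \cite{HK}. All these results concern $S^3$ and use a projection or a braid.

We remove both restrictions. Our formula holds for every knot, null-homologous or not, in every rational homology sphere, and for every Heegaard diagram of it.

Heegaard diagrams have been used for quantum invariants before. Kuperberg \cite{Ku} defined invariants of closed framed manifolds from Hopf algebras, and we rely on their comparison with the Witten-Reshetikhin-Turaev invariant in \cite{CC,CK,CKS}. Lescop \cite{Les} computed the Casson-Walker invariant, which is the first coefficient of the Ohtsuki series, from a Heegaard diagram. Anghel and Juh\'asz \cite{AJ} obtained the Jones polynomial from a decorated Heegaard diagram of a braid closure.

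The proof has three steps. At a root of unity the inverse determinant becomes a finite state sum. This sum obeys the same surgery formula as the Witten-Reshetikhin-Turaev invariant. The two agree on closed manifolds, and varying the framing then recovers every color of the knot.

\subsection{Statement of the main result}
Let $M$ be an oriented rational homology sphere, $d=|H_1(M,\BZ)|$, and $K\subset M$ an oriented knot. Let $\cH=(\Sigma,\alpha_1,\dots,\alpha_g,\beta_1,\dots,\beta_g,w,z)$ be a doubly pointed Heegaard diagram of $(M,K)$, as in \cite{OS1}. Orient the curves so that $\det(\alpha_i\cdot\beta_j)=d$, and choose a starting point on each $\alpha_i$. Let $C$ be the set of {\em crossings} of the $\alpha$-curves with the $\beta$-curves, and $\e_c=\pm1$ the sign of $c\in C$. Write $c<c'$ if $c$ precedes $c'$ on one $\alpha$-curve.

\begin{definition}
Let $\cA$ be the algebra over $R=\BZ[1/2d][[q-1]]$ generated by $X_c^{\pm1}$, $c\in C$, where
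$$X_cX_{c'}=qX_{c'}X_c\quad\text{if } c<c',$$
and variables on different $\alpha$-curves commute. The {\em canonical monomial} of $\y\in\BZ^C$ is
$X^\y=q^{-\frac12\sum_{c<c'}y_cy_{c'}}\prod_cX_c^{y_c}$, with factors in increasing order. Let $B=(b_{ij})$ be the $g$ by $g$ matrix
$$b_{ij}=\sum_{c\in\alpha_i\cap\beta_j}\e_cX_c,\qquad\text{and put}\qquad \Ferm(\cH)=\det B .$$
\end{definition}

The determinant is unambiguous because entries of different rows commute, as in \cite{CF}. Let $\Lambda\subset\BZ^C$ consist of the vectors whose sum along each of the $2g$ curves is $1$. Its non-negative elements are the Heegaard Floer {\em generators}, and $\Ferm(\cH)=\sum_\x\sign(\x)X^\x$ is a signed sum over them. A generator has an absolute Maslov grading $\gr=\gr_w\in\BZ[1/2d]$, see \cite{OS2}, and an Alexander grading $A=\frac12(\gr_w-\gr_z)$. Put
$$\Delta(t)=\sum_\x\sign(\x)\,t^{A(\x)} .$$
The following is well known \cite{OS1}.

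\begin{theorem}\label{thm.alex}
If $K$ is null-homologous, then $\Delta$ is its symmetric Alexander polynomial, normalized by $\Delta(1)=d$.
\end{theorem}

A {\em chain} $D$ is a rational combination of the regions of the diagram, and $e(D)$ is its Euler measure. Let $D_1,\dots,D_4$ be its multiplicities around a crossing $c$, counterclockwise from an $\alpha$-ray. Put
$$\delta D(c)=D_1-D_2+D_3-D_4,\qquad D(c)=\tfrac14(D_1+D_2+D_3+D_4),\qquad D(\x)=\sum_cx_cD(c).$$

\begin{definition}\label{def.eval}
Extend $\gr$ and $A$ from the generators to $\Lambda$ by requiring that, whenever $\delta D=\x-\x'$,
\begin{equation}\label{eq.gr}
\gr(\x)-\gr(\x')=e(D)+D(\x)+D(\x')-2D(w),\qquad A(\x)-A(\x')=D(z)-D(w).
\end{equation}
The {\em $n$-evaluation} is the $R$-linear map
$$\tr_n(X^{-\x})=q^{-\gr(\x)-nA(\x)},\qquad \x\in\Lambda .$$
\end{definition}

Choose a generator $\x_0$ and write $\Ferm(\cH)=dX^{\x_0}(1-N)$. The inverse of $\Ferm(\cH)$ is the geometric series
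$$1/\Ferm(\cH)=\frac1d\sum_{k\ge0}N^kX^{-\x_0}.$$
Its termwise $n$-evaluation converges in $R$, by Lemma \ref{lem.conv}.

We recall the invariant that it computes. Let $p\ge5$ be a prime not dividing $d$, and $\z$ a primitive $p$th root of unity. For $r\in\BZ_{(p)}$ we define $\z^r$ by reducing $r$ modulo $p$, and we put $\{r\}=\z^{r/2}-\z^{-r/2}$ and $[r]=\{r\}/\{1\}$. Let $\tau_p(M)$ be the $SO(3)$ invariant \cite{KM}, with $\tau_p(S^3)=1$. For $0\le n\le p-2$, let $\tau_p(M,K;n)$ be the invariant of $M$ containing $K$, colored by the $(n+1)$-dimensional representation. We divide it by $[n+1]$ and by the framing factor $\z^{fn(n+2)/4}$, where $f\in\frac1d\BZ$ is the self-linking number.

\begin{definition}\label{def.J}
The {\em colored Jones function} $J_n(M,K;q)\in R$ is the series such that
$$J_n(M,K;\z)=\Bigl(\frac dp\Bigr)\tau_p(M,K;n)\quad\text{in }\BZ_p[\z]$$
for all primes $p\ge\max(5,n+2)$ not dividing $d$. Here $(\frac dp)$ is the Legendre symbol.
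\end{definition}

There is at most one such series: if a series vanishes at $\z$, then $p$ divides its first nonzero coefficient. For $M=S^3$ it is the colored Jones polynomial; the right-handed trefoil has $J_1=q^{-1}+q^{-3}-q^{-4}$. For $n=0$ it is the Ohtsuki series of $M$ \cite{Oh,Ro}. We do not assume its existence, which is part of our main result.

\begin{theorem}\label{thm.main}
For every knot $K$ in a rational homology sphere $M$, every doubly pointed Heegaard diagram $\cH$ of $(M,K)$, and every $n\ge0$,
$$J_n(M,K;q)=\tr_n\bigl(1/\Ferm(\cH)\bigr).$$
\end{theorem}

As in \cite{GL}, the Melvin-Morton-Rozansky formula is an immediate consequence. It was proved in \cite{BG} for $S^3$; see \cite{Ro} for rational homology spheres.

\begin{corollary}\label{cor.MMR}
Coefficientwise in $\BQ[[u]]$, we have $\lim_{n\to\infty}J_n(M,K;e^{u/n})=1/\Delta(e^u)$.
\end{corollary}

\begin{remark}
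The freedom of diagram matters already in $S^3$. The matrices of \cite{GL} and \cite{HuL} have size one less than the number of crossings and of braid strands, respectively. Ours can have size one more than the tunnel number. For all torus knots and two-bridge knots it can have size one.
\end{remark}

\begin{remark}
The hypothesis on $M$ is exactly what is needed to expand the inverse: if $b_1(M)>0$, then $\Ferm(\cH)$ vanishes at $q=X_c=1$. Unlike the series of \cite{GL}, ours need not terminate. We treat only $\mathfrak{sl}_2$.
\end{remark}

\section{A Master Theorem at a root of unity}

From now on $p\ge5$ is a prime not dividing $d$. We use the $q$-binomial theorem in the form
\begin{equation}\label{eq.binom}
\sum_j\qb rj u^j=\prod_{i=1}^r\bigl(1+u\z^{i-(r+1)/2}\bigr),\qquad \qb rj=\frac{[r]!}{[j]![r-j]!},\quad 0\le r<p .
\end{equation}
Let $\cA_p$ be the $\BZ_p[\z]$-algebra obtained from $\cA$ by setting $q=\z$ and $X_c^p=1$. The monomials $X^\y$, $\y\in\BF_p^C$, form a basis.

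\begin{definition}
A {\em state} is a vector $\y\in\BN^C$ whose sum along each curve is $p-1$. Put
$$\wt(\y)=([p-1]!)^g\prod_c\frac{\e_c^{y_c}}{[y_c]!},\qquad \Bos(\cH)=\sum_{\text{states }\y}\wt(\y)X^\y .$$
\end{definition}

Since $p-1$ is even, the weights do not depend on the orientations of the curves.

\begin{theorem}\label{thm.master}
In $\cA_p$ we have $\Bos(\cH)\,\Ferm(\cH)=d$.
\end{theorem}

\begin{proof}
We adapt Wiebe's lemma on regular sequences \cite{Wi}. Adjoin central variables $z_1,\dots,z_g$, let $I$ be the ideal generated by the $z_j^p$, and put $Y_i=\sum_jb_{ij}z_j$. By the $q$-multinomial theorem, $\Bos(\cH)$ is the coefficient of $\prod z_j^{p-1}$ in $\prod Y_i^{p-1}$, and $Y_i^p=\sum_j(\alpha_i\cdot\beta_j)z_j^p$.

Let $u_{ij}=Y_i^{p-1}b_{ij}$ and $v_{ij}=(\alpha_i\cdot\beta_j)z_j^{p-1}$. Then $\sum_ju_{ij}z_j=\sum_jv_{ij}z_j\in I$. So the $i$th rows of $u$ and $v$ differ by a combination of the vectors $z_a\mathbf e_b-z_b\mathbf e_a$, with coefficients that commute with all other rows.

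Consider a determinant with one row $z_a\mathbf e_b-z_b\mathbf e_a$ and the other rows taken from $u$ or $v$. Up to sign, it is the determinant obtained by deleting that row and merging columns $a,b$ into $z_a\,\mathrm{col}_a+z_b\,\mathrm{col}_b$. Modulo $I$ this column is a combination of the others with central coefficients, so the determinant lies in $I$. Exchanging one row at a time gives $\det u\equiv\det v$, that is,
$$\Bigl(\prod Y_i^{p-1}\Bigr)\Ferm(\cH)\equiv d\prod z_j^{p-1}\pmod I .$$
Compare the coefficients of $\prod z_j^{p-1}$.
\end{proof}

\section{The chains of a diagram}\label{sec.chains}

For later use, we allow the $\alpha$-system to contain, besides closed curves, loops based at a point $o$ and otherwise disjoint. Let $h_1(D),h_2(D),\dots$ be the multiplicities of $D$ in the sectors at $o$, in counterclockwise cyclic order. All crossings are right angles. The Euler measure of a region is its Euler characteristic minus $\frac12-\frac{\vartheta}{2\pi}$ for each corner of angle $\vartheta$. It is additive under subdivision.

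The {\em jump} of $D$ along an oriented curve is its multiplicity on the left minus that on the right. At a crossing $c$, the jump increases by $\delta D(c)$ along $\alpha$ and decreases by $\delta D(c)$ along $\beta$. In particular, $\delta D$ sums to zero along each closed curve that avoids $o$.

\begin{lemma}\label{lem.skew}
For any chains $D,E$,
$$E(\delta D)-D(\delta E)=\hf\sum_\nu\bigl(h_\nu(D)h_{\nu+1}(E)-h_{\nu+1}(D)h_\nu(E)\bigr).$$
If there are no loops, the right side is zero.
\end{lemma}

\begin{proof}
A crossing contributes $\frac12\bigl((D_1+D_3)(E_2+E_4)-(D_2+D_4)(E_1+E_3)\bigr)$ to the left side. This is the sum, over the four edges leaving it, of $\pm\frac12(D_{\rm left}E_{\rm right}-D_{\rm right}E_{\rm left})$, with plus for $\alpha$ and minus for $\beta$. The two ends of an edge cancel. The ends at $o$ are missing from the sum, and their negatives give the right side.
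\end{proof}

\begin{lemma}\label{lem.gr}
The extension in Definition \ref{def.eval} exists and is unique. The function $\gr$ is quadratic and $A$ is affine, with coefficients in $\BZ[1/2d]$.
\end{lemma}

\begin{proof}
For $\x,\x'\in\Lambda$, the vector $\x'-\x$ bounds a 1-chain on the $\alpha$-curves and another on the $\beta$-curves. The $2g$ curves span a subgroup of index $d$ in $H_1(\Sigma,\BZ)$. So the difference of the two 1-chains, corrected by multiples of the curves, bounds a chain $D$ with coefficients in $\frac1d\BZ$. It satisfies $\delta D=\x-\x'$. Since the curves are independent, $D$ is unique up to a constant, and constants do not affect \eqref{eq.gr}.

By Lemma \ref{lem.skew}, the right sides of \eqref{eq.gr} are additive under composition of chains. For generators, \eqref{eq.gr} is the index formula of Lipshitz \cite{Li}, extended to rational chains by Lee and Lipshitz \cite{LL}.
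\end{proof}

\section{A state sum for the colored Jones function}

Put $G=\gr-A=\frac12(\gr_w+\gr_z)$, so that $\gr+nA=G+(n+1)A$. For a state $\y$, the vector $-\y$ is congruent modulo $p$ to $p\x_0-\y\in\Lambda$. Hence $G(-\y)$ and $A(-\y)$ are defined modulo $p$. For $\mu\in\BF_p$ put
$$Z(\cH,\mu)=\frac1d\sum_{\text{states }\y}\wt(\y)\,\z^{-G(-\y)-\mu A(-\y)} .$$

\begin{theorem}\label{thm.state}
For $0\le n\le p-2$ we have $Z(\cH,n+1)=(\frac dp)\,\tau_p(M,K;n)$.
\end{theorem}

\begin{example}\label{ex.tref}
The genus one diagram of the right-handed trefoil has three crossings, with gradings $(\gr,A)=(0,1),(-1,0),(-2,-1)$, and $\Ferm(\cH)=X_1-X_2+X_3$. A bigon containing $w$ joins the second crossing to the first, and a bigon containing $z$ joins it to the third. Applying \eqref{eq.gr} to combinations of these bigons gives
$$\tr_nX^{(i,-1-i-j,j)}=q^{1+(n+1)(i-j)-ij/2},\qquad Z(\cH,\mu)=\sum_{i+j<p}\qb{i+j}i\z^{1+\mu(i-j)-ij/2}.$$
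For $p=5$ and $\mu=\pm2$, the terms with $i+j=0,\dots,4$ give $\z$ times
$$1,\qquad \z^2+\z^3,\qquad 1+\z+2\z^4,\qquad 2\z+\z^2,\qquad 2\z^3-1 .$$
The total is $\z^{-1}+\z^{-3}-\z^{-4}$, the value of the Jones polynomial.
\end{example}

\section{Proof of Theorem \ref{thm.main}}\label{sec.main}

We deduce the main theorem from Theorem \ref{thm.state}, whose proof occupies the remaining sections.

\begin{lemma}\label{lem.conv}
Let $\varphi$ be a rational polynomial of degree at most $2$ on $\Lambda$, and put $\tr_\varphi X^{-\x}=q^{\varphi(\x)}$. Then $\tr_\varphi(1/\Ferm(\cH))$ converges $(q-1)$-adically. If $\varphi$ has coefficients in $\BZ_{(p)}$, its value at $q=\z$ is $\frac1d\sum_\y\wt(\y)\z^{\varphi(-\y)}$, summed over the states.
\end{lemma}

\begin{proof}
We have $N=\frac1d\sum_\x\sign(\x)(1-X^{-\x_0}X^\x)$. So $N^k$ is a combination of products of $k$ factors of the form $1-{}$monomial. Such a product, times $X^{-\x_0}$, evaluates to
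\begin{equation}\label{eq.cube}
\sum_{\mathbf s\in\{0,1\}^k}(-1)^{|\mathbf s|}q^{\psi(\mathbf s)},
\end{equation}
where $\psi$ has degree at most $2$. The coefficient of $(q-1)^j$ in $q^{\psi(\mathbf s)}$ has degree at most $2j$ in $\mathbf s$, so its alternating sum vanishes if $2j<k$. This proves convergence.

Modulo $\z-1$, the algebra $\cA_p$ is the group algebra of a $p$-group over $\BF_p$, and $N$ lies in its nilpotent augmentation ideal. So the geometric series converges in $\cA_p$ to the inverse of $\Ferm(\cH)$. By Theorem \ref{thm.master}, this inverse is $\Bos(\cH)/d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Lemmas \ref{lem.gr} and \ref{lem.conv}, $\tr_n(1/\Ferm(\cH))$ lies in $R$ and has the value $Z(\cH,n+1)$ at $\z$. By Theorem \ref{thm.state} it satisfies Definition \ref{def.J}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.MMR}]
Put $q=e^h$, $t=e^u$, and evaluate $X^{-\x}$ to $q^{-G(\x)}t^{-A(\x)}$. Since $A$ is affine, the coefficient of $u^ih^j$ in the analogue of \eqref{eq.cube} vanishes if $i+2j<k$. So $1/\Ferm(\cH)$ evaluates to a series $S(u,h)\in\BQ[[u,h]]$. At $h=0$ the evaluation is multiplicative. Therefore
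\begin{equation}\label{eq.S}
S(u,0)=1/\Delta(e^u),\qquad S((n+1)h,h)=\tr_n(1/\Ferm(\cH)).
\end{equation}
Now put $h=u/n$ and apply Theorem \ref{thm.main}.
\end{proof}

\section{Heegaard moves}\label{sec.moves}

Consider a diagram, possibly with loops, which contains the curves of $\cH$ and the generator $\x_0$. Chains now have coefficients in $\BZ_{(p)}$, and congruences are modulo $p$. The {\em marked values} of a chain are its multiplicities at $w,z$ or, if there are loops, in the sectors at $o$. Put
$$\y_D=(p-1)\x_0+\delta D,\qquad Q(D)=e(D)+2D(\x_0)-D(\delta D),\qquad \Phi=\sum_D\wt(\y_D)\z^{Q(D)} .$$
The sum is over the chains with prescribed marked values for which $\y_D$ has entries in $\BN$. These entries sum to $p-1$ along each $\beta_j$. Since $\y_D$ and the marked values determine $D$, the sum is finite. By \eqref{eq.gr},
\begin{equation}\label{eq.ZPhi}
Z(\cH,\mu)=\frac1d\,\z^{-G(\x_0)-\mu A(\x_0)}\sum_a\z^{-\mu a}\,\Phi\big|_{D(w)=a/2,\ D(z)=-a/2}.
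\end{equation}
If the marked values of $E$ vanish, Lemma \ref{lem.skew} gives
\begin{equation}\label{eq.DE}
Q(D+E)-Q(D)\equiv e(E)-E(\y_D+\y_{D+E}).
\end{equation}

\begin{lemma}\label{lem.moves}
The following moves, performed away from the marked points, preserve $\Phi$:
\begin{itemize}
\item[(a)] a finger move that creates two crossings;
\item[(b)] a slide of an $\alpha$-curve or loop $\gamma$ over a closed curve $\alpha_i$ that avoids $o$, along a band disjoint from the $\beta$-curves.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $E$ be the new bigon, with corners $c,c'$ of opposite signs. Group together the chains that differ by multiples of $E$. In a group, $r=y_c+y_{c'}$ is constant, and adding $E$ changes $Q$ by $(1-r)/2$, by \eqref{eq.DE}. So the group contributes a multiple of $\sum_j(-1)^j\qb rj\z^{j(1-r)/2}$. By \eqref{eq.binom} this vanishes for $r>0$.

The chains with $r=0$ correspond to those of the old diagram. If the finger passes from multiplicity $m_1$ through $m_2$ into $m_3$, the bigon receives $m_1-m_2+m_3$. The Euler measures of the three old regions change by $-\frac12,\frac12,-\frac12$, and $e(E)=\frac12$. So $Q$ is preserved.

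(b) Let $c_1,c_2,\dots$ be the crossings of $\alpha_i$, starting from the band, and $c_1',c_2',\dots$ their new neighbors on $\gamma$. Group together the chains that differ by combinations of the thin rectangles $c_sc_s'c_{s+1}'c_{s+1}$. In a group, $r_s=y_{c_s}+y_{c_s'}$ and $j=\sum_sy_{c_s'}$ are constant, all distributions of the $y_{c'_s}$ occur, and $\sum r_s=p-1+j$. By \eqref{eq.DE}, adding the $s$th rectangle changes $Q$ by $-(r_s+r_{s+1})/2$. Hence
$$Q\equiv\text{const}\pm\sum_sy_{c_s'}\,(r_1+\dots+r_{s-1}+\hf r_s).$$
By \eqref{eq.binom}, the group contributes a multiple of the coefficient of $u^j$ in $\prod_{k=1}^{p-1+j}(1+u\z^{\pm(k-1/2)})$. For $1\le j\le p-1$ this product is $1+u^p$ times a polynomial of degree $j-1$, so the coefficient vanishes.

The chains with $j=0$ are of the form $D+\phi\Pi$. Here $D$ is a chain of the old diagram, $\Pi$ is the union of the band and the thin annulus along $\alpha_i$, and $\phi$ cancels the jump of $D$ at the foot of the band. We have $\delta\Pi=0$, $e(\Pi)=-1$, $\Pi(\x_0)=\frac12$ and $\Pi(\delta D)=0$. So $Q$ is preserved.
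\end{proof}

\begin{corollary}\label{cor.inv}
$Z(\cH,\mu)$ is an invariant $Z(M,K,\mu)$ of the pair. Its value at $\mu=\pm1$ is an invariant $Z(M)$ of $M$, and $Z(S^3)=1$.
\end{corollary}

\begin{proof}
Any two diagrams of $(M,K)$, or any two singly pointed diagrams of $M$, are related by finger moves, handle slides, stabilizations and their inverses, away from the base points \cite{OS1,Ju}. A generator keeps its absolute gradings when it is included in the larger diagram \cite{OS2}. So \eqref{eq.ZPhi} and Lemma \ref{lem.moves} cover finger moves and $\alpha$-slides. Exchanging $\alpha$ with $\beta$ and reversing $\Sigma$ preserves $\e_c$, $\delta$ and $Q$, which covers $\beta$-slides.

A stabilization adds a crossing $c$ with $y_c=p-1$, and leaves the weights unchanged. It lowers $e(D)$ and raises $2D(\x_0)$ by the same amount $2D(c)$. Finally, $G+A=\gr_w$ and $G-A=\gr_z$ each involve only one base point.
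\end{proof}

\section{Surgery}

Give $K$ a framing with self-linking number $f\ne0$, and put $\s=\sign(f)$. Let $M'$ be the result of surgery. Then $d'=|H_1(M',\BZ)|=|f|d$, and we assume $p\nmid d'$. Put $\Gamma_f=\sum_{b\in\BF_p}\z^{fb^2}$. This section proves the following formula.

\begin{theorem}\label{thm.surg}
For $\eta=\pm1$,
\begin{equation}\label{eq.surg}
-\s\{1\}\z^{-3\s/4}\,\Gamma_f\,Z(M')=\eta\sum_{\mu\in\BF_p}\z^{f(\mu^2-1)/4+\eta\mu/2}\,\{\mu\}\,Z(M,K,\mu).
\end{equation}
\end{theorem}

Choose $\cH$ so that $K$ is a core of the $\alpha$-handlebody, with meridian $m=\alpha_1$. Represent the framing by a curve $l\subset\Sigma$ that meets $m$ in one point $o$ and misses $\alpha_2,\dots,\alpha_g$. Near $o$, let $m$ point east and $l$ north, with $w$ north and $z$ south of $m$. Replacing $m$ by $l$ gives a diagram $\cH'$ of $M'$. We place its base points $w'$ west and $z'$ east of $l$, and mark its gradings by primes.

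We work in the diagram that contains both $m$ and $l$, as loops at $o$. Number the quadrants at $o$ counterclockwise from the northeast. For a chain $D$ put
$$k=h_1-h_2+h_3-h_4,\quad a=\hf(h_1+h_2-h_3-h_4),\quad b=\hf(h_2+h_3-h_1-h_4),\quad \bar h=\tfrac14\textstyle\sum h_\nu .$$
The sums of $\y_D$ along $m$ and $l$ are $p-1-k$ and $k$. Lemma \ref{lem.skew} reads
\begin{equation}\label{eq.skew}
E(\delta D)-D(\delta E)=a(D)b(E)-b(D)a(E).
\end{equation}
The quantity $\hat Q=Q-2\bar h$ is unchanged when a constant is added to $D$. Let $\Phi_k(a,b)=\sum\wt(\y_D)\z^{\hat Q(D)}$, summed over the chains modulo constants with the given $k,a,b$ and with $\y_D$ non-negative and integral.

\subsection{A four-term relation}

\begin{proposition}\label{prop.four}
For $0\le k\le p-2$,
$$\z^{-a/2}\Phi_k(a,b+\hf)-\z^{a/2}\Phi_k(a,b-\hf)=\z^{-b/2}\Phi_{k+1}(a-\hf,b)-\z^{b/2}\Phi_{k+1}(a+\hf,b).$$
\end{proposition}

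\begin{proof}
Cutting $\Sigma$ along $m\cup l$ gives a square with $g-1$ handles. Its corners are the four quadrants. Side $\nu$ runs from corner $\nu$ to corner $\nu+1$, and the sides are $m,l,-m,-l$. Add a smooth loop $\gamma$ that leaves corner 1, runs parallel to the four sides, and returns to corner 1. It divides that corner into three sectors. Prescribe marked values so that the sector next to side 1 exceeds each of the other two by $1$. Then every contributing chain $\tilde D$ has $\y_{\tilde D}$ of sum $1$ along $\gamma$.

After sliding twice over each of $\alpha_2,\dots,\alpha_g$, the loop $\gamma$ can be shrunk to a loop without crossings. No chain contributes there, so $\Phi=0$ by Lemma \ref{lem.moves}.

We compute the same sum in the original position. The unit on $\gamma$ sits at the neighbor $c'$ of a crossing $c$ on some side $\nu$. Let $E$ be the thin strip between $\gamma$ and the sides, from corner 1 to the segment $cc'$. Then $\delta E=c'-c$, and $D=\tilde D-E$ has no jump along $\gamma$. So the terms correspond to triples $(D,\nu,c)$. With $\y=\y_D$, we have $\wt(\y_{\tilde D})=\pm[y_c]\wt(\y)$, where the sign is minus for $\nu=3,4$. Passing from $\nu-1$ to $\nu$ lowers $h_\nu(D)$ by $1$.

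For a vector $\mathbf v$, let $S_c(\mathbf v)$ be $\frac12v_c$ plus the sum of its entries before $c$ on side $\nu$. Let $r_\nu$ be the sum of $\x_0-\frac12\delta D$ over the earlier sides. Let $\phi_\nu=h_\nu(D)-h_{\nu-1}(D)$ be the jump of $D$ at the start of side $\nu$, and $Y_\nu$ the sum of $\y$ along that side. For suitable marked values we get the following table.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|c}
\nu&(k,a,b)\text{ of }D&r_\nu&\phi_\nu&Y_\nu&E(\delta E)\\\hline
1&(k,a,b+\frac12)&0&a+\frac k2&p-1-k&0\\
2&(k+1,a-\frac12,b)&1+\frac{k+1}2&b-\frac{k+1}2&k+1&0\\
3&(k,a,b-\frac12)&1&-a+\frac k2&p-1-k&-\frac12\\
4&(k+1,a+\frac12,b)&2+\frac{k+1}2&-b-\frac{k+1}2&k+1&-\frac12
\end{array}$$
The last column reflects the fact that for $\nu\ge3$ the strip has already passed $c$ on the opposite side. Now $Q(\tilde D)-Q(D)=e(E)+E(2\x_0-\delta D)-D(\delta E)-E(\delta E)$, where
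$$e(E)=\text{const}-\tfrac\nu4,\qquad E(2\x_0-\delta D)=r_\nu+S_c(\x_0-\hf\delta D),\qquad D(\delta E)=\hf\bigl(\phi_\nu+S_c(\delta D)\bigr).$$
Also $2\bar h(D)=\text{const}-\nu/2$ and $\x_0-\delta D\equiv-\y$. Hence
$$Q(\tilde D)\equiv\text{const}+\hat Q(D)+\omega_\nu-S_c(\y),\qquad \omega_\nu=r_\nu-\tfrac34(\nu-1)-\hf\phi_\nu-E(\delta E).$$
The sum over $c$ telescopes: $\sum_c[y_c]\z^{-S_c(\y)}=[Y_\nu]\z^{-Y_\nu/2}$. By the table, $\omega_\nu-\frac12Y_\nu-\frac k4-\frac12$ is congruent to $-\frac a2,-\frac b2,\frac a2,\frac b2$ for $\nu=1,2,3,4$. The corresponding factors $\pm[Y_\nu]$ are $[k+1]$ times $-1,1,1,-1$. Since $[k+1]\ne0$, the relation follows.
\end{proof}

\subsection{Comparison of gradings}
Put $G_0=G(\x_0)$ and $A_0=A(\x_0)$.

\begin{lemma}\label{lem.comp}
Let $\x=\x_0-\delta D$ be integral. If $\x$ is supported on $\cH$, so that $k=0$, then
$$A(\x)=A_0+a+fb,\qquad \hat Q(D)-ab=G_0-G(\x)-2bA(\x)+fb^2 .$$
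If $\x$ is supported on $\cH'$, so that $k=-1$, then
$$fA'(\x)=A_0+a+fb,\qquad \hat Q(D)-ab=G_0-G'(\x)+f\bigl(b-A'(\x)\bigr)^2+\frac1{4f}+\frac{f-3\s}4 .$$
\end{lemma}

\begin{proof}
Since $l=fm$ in the rational homology of the knot complement, there is a chain $P$ with $\delta P=0$, $b(P)=1$ and $a(P)=-f$. By Hedden and Levine \cite[Proposition 1.3]{HeL}, the number
$$-\hf\bigl(e(P)+2P(\x)-2\bar h(P)\bigr)$$
equals $A(\x)$ on $\cH$ and $fA'(\x)$ on $\cH'$; the sign is the one compatible with \eqref{eq.gr}. By \eqref{eq.skew}, $P(\delta D)=a+fb$. This proves both formulas for the Alexander gradings.

In the first case $D-bP$ is a chain of $\cH$, so $\hat Q(D-bP)=G_0-G(\x)$. Therefore
\begin{equation}\label{eq.k0}
\hat Q(D)=G_0-G(\x)-2bA_0-bP(\delta D)=G_0-G(\x)-b\bigl(A_0+A(\x)\bigr).
\end{equation}
Substituting $a=A(\x)-A_0-fb$ gives the claim.

For the second case we may assume that $l$ was chosen so that the northwest quadrant is a small triangle $T$, with a vertex at the point of $\x_0$ on $m$. Then $\x_0'=\x_0-\delta T$ is a generator of $\cH'$, with gradings $G_0',A_0'$. We have $a(T)=b(T)=\frac12$ and $\hat Q(T)=\frac14$. In particular $A_0'=s/f+\frac12$, where $s=A_0+\frac12$.

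Let $\hat Q'$ be defined like $\hat Q$, using $\x_0'$. By \eqref{eq.skew}, $\hat Q(D)=\frac14+\hat Q'(D-T)+\frac12(b-a)$. Formula \eqref{eq.k0} for $\cH'$, where $-a$ plays the role of $b$, gives
$$\hat Q'(D-T)=G_0'-G'(\x)+(a-\hf)\bigl(A_0'+A'(\x)\bigr).$$
Since $a-\frac12=f(A'(\x)-b)-s$, we obtain
$$\hat Q(D)-ab=G_0'-G'(\x)+f\bigl(b-A'(\x)\bigr)^2-s^2/f .$$

It remains to find $G_0'-G_0$. A Whitney triangle of index zero that misses the base point raises the absolute grading by $(c_1^2-2\chi-3\s)/4$, computed in the surgery cobordism \cite[Theorem 7.1]{OS2}. For the small triangle $T$ this is $v^2/4f-(2+3\s)/4$, where $v$ is the value of $c_1$ on the rational class of square $f$.

Use $w$ and $z$, placed east of $l$, in turn as the base point. In $\cH'$ both lie in the region of $z'$. So the shift for $z$ exceeds that for $w$ by $2A_0$. The two $\mathrm{Spin}^c$ structures differ by the dual of the core of the 2-handle, so $v_z-v_w=\pm2f$. Hence $v_w^2=(2A_0-f)^2$ (compare \cite{HeL}), and
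$$(G_0'-A_0')-(G_0+A_0)=\frac{(2A_0-f)^2}{4f}-\frac{2+3\s}4 .$$
This says that $G_0'-s^2/f=G_0+1/4f+(f-3\s)/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.surg}}
Let $\xi$ be an indeterminate, with all its rational powers. For $b\in\BZ_{(p)}$ form the finite sum
$$\Psi_k(b)=\sum_a\xi^a\z^{-ab}\,\Phi_k(a,b).$$
Let $L$ be the shift $b\mapsto b+\frac12$, and $U$ multiplication by $\xi^{1/2}\z^{-b}$. Then $LU=\z^{-1/2}UL$, and Proposition \ref{prop.four} becomes $(L-L^{-1})\Psi_k=(U-U^{-1})\Psi_{k+1}$. Lemma \ref{lem.op} of the Appendix gives
$$(U^p-U^{-p})(L-L^{-1})\Psi_{p-1}=(L^p-L^{-p})(U-U^{-1})\Psi_0 .$$
For fixed $b$, every state of $\cH$ contributes exactly once to $\Psi_0(b)$, and every state of $\cH'$ exactly once to $\Psi_{p-1}(b)$. By Lemma \ref{lem.comp}, $\xi^{fb}\Psi_0(b)$ depends only on $b$ modulo $p$. So on the right $L^p$ acts as $\xi^{-fp/2}$, while $U^p=\xi^{p/2}$. Divide by $\xi^{p/2}-\xi^{-p/2}$ and let $\xi\to1$:
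\begin{equation}\label{eq.lim}
\Psi_{p-1}(b+\hf)-\Psi_{p-1}(b-\hf)=f\,\{2b\}\,\Psi_0(b).
\end{equation}
At $\xi=1$, Lemma \ref{lem.comp} evaluates both functions. For $k=p-1$ we apply it to $D+pT$, which is congruent to $D$. The result is
\begin{align*}
\Psi_0(b)&=d\,\z^{G_0+fb^2}Z(M,K,2b),\\
\Psi_{p-1}(b)&=\z^{G_0+1/4f+(f-3\s)/4}\sum_{\text{states }\y\text{ of }\cH'}\wt(\y)\,\z^{-G'(-\y)+f(b-A'(-\y))^2}.
\end{align*}
Multiply \eqref{eq.lim} by $\z^{\eta b}$ and sum over $b\in\BF_p$. Since $\sum_b\z^{\eta b+f(b-A')^2}=\Gamma_f\z^{\eta A'-1/4f}$, the left side becomes
$$-\eta\{1\}\,\z^{G_0+(f-3\s)/4}\,\Gamma_f\,d'\,Z(\cH',-\eta).$$
Finally $Z(\cH',-\eta)=Z(M')$ and $fd=\s d'$. Putting $\mu=2b$ gives \eqref{eq.surg}. \qed

\section{Proof of Theorem \ref{thm.state}}

Put $W(M)=(\frac dp)\tau_p(M)$ and $W(M,K,\mu)=(\frac dp)\tau_p(M,K;\mu-1)$ for $1\le\mu\le p-1$. Since $\z^{1/4}$ has order $p$, the symmetry principle \cite{KM,Le} says that $W(M,K,p-\mu)=W(M,K,\mu)$. So the definition of $\tau_p$ by surgery gives
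\begin{equation}\label{eq.RT}
\tau_p(M')=\frac{\sum_{\mu=1}^{p-1}\z^{f(\mu^2-1)/4}\{\mu\}^2\,\tau_p(M,K;\mu-1)}{\sum_{\mu=1}^{p-1}\z^{\s(\mu^2-1)/4}\{\mu\}^2}.
\end{equation}
The denominator equals $-2\s\{1\}\z^{-3\s/4}\Gamma_\s$, and $\Gamma_f=(\frac{dd'}p)\Gamma_\s$. Hence $W$ also satisfies \eqref{eq.surg}, for both values of $\eta$. The term $\mu=0$ is zero in any case.

\subsection{Closed manifolds}
By Lemma \ref{lem.conv} and Corollary \ref{cor.inv}, the series $\tr_0(1/\Ferm(\cH))$ depends only on $M$. Write it as
$$S_M=\tfrac1d\bigl(1+\theta(M)(q-1)+\cdots\bigr).$$
Let $\lambda$ be the Casson-Walker invariant in Casson's normalization, which is half of Walker's.

\begin{lemma}\label{lem.casson}
$\theta(M)=6\lambda(M)$.
\end{lemma}

\begin{proof}
Let $K$ be null-homologous, so that $f$ is an integer. Average \eqref{eq.surg} over $\eta$, and use $\sum_\mu\z^{f\mu^2/4+a\mu}=\Gamma_f\z^{-a^2/f}$. Let $\cL$ be the substitution $t^a\mapsto q^{-a^2/f}$, the Laplace transform of \cite{BBL}. With $S(u,h)$ as in \eqref{eq.S}, we obtain
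$$-2\s(q^{1/2}-q^{-1/2})\,q^{(f-3\s)/4}S_{M'}=\cL\bigl((t-2+t^{-1})S(u,h)\bigr).$$
Indeed, the right side is a combination of three series of the kind in Lemma \ref{lem.conv}, with $\varphi=-G-(j-A)^2/f$ and $j=0,\pm1$. So the two sides agree at $\z$ for all large $p$, and hence as power series.

The map $\cL$ kills odd powers of $u$ and sends $u^{2j}$ to $\frac{(2j)!}{j!}(-h/f)^j$. By Theorem \ref{thm.alex} and \eqref{eq.S}, $dS(u,h)=1+\theta(M)h-cu^2+\cdots$, where $c=\Delta''(1)/2d$. The coefficients of $h^2$ give
$$\theta(M')-\theta(M)=-\frac{(f-\s)(f-2\s)}{4f}+\frac{6c}f .$$
By Walker's surgery formula \cite{Wa}, the right side is $6\lambda(M')-6\lambda(M)$. So $\theta-6\lambda$ is unchanged by such surgeries, and it vanishes on $S^3$.

By Ohtsuki's diagonalization lemma \cite{Oh}, the connected sum of $M$ with suitable lens spaces $L(f_i,1)$ is obtained from $S^3$ by integral surgery on a link with diagonal linking matrix. Both these surgeries and the connected sums are sequences of surgeries on null-homologous knots with nonzero framings.
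\end{proof}

\begin{proposition}\label{prop.closed}
$Z(M)=W(M)$.
\end{proposition}

\begin{proof}
Let $H$ be the Borel subalgebra of the small quantum $\mathfrak{sl}_2$ at $\z$. We use three facts, each up to a factor that is a root of unity.
\begin{itemize}
\item Kuperberg's invariant of $M$ for $H$ equals $dZ(M)$, for any framing (Proposition \ref{prop.kup}).
\item For some framing, it equals the Hennings invariant for the Drinfeld double of $H$ \cite[Theorem 1.1]{CC}.
\item For $p\nmid d$, this Hennings invariant is $d$ times the $SO(3)$ invariant \cite{CK,CKS}.
\end{itemize}
Hence $Z(M)=\pm\z^j\tau_p(M)$ for some $j$, except that the orientation conventions of these papers might combine to give $\tau_p(-M)=\overline{\tau_p(M)}$ instead, for all $M$ and $p$.

One example excludes the second possibility. Let $p=5$, and let $M'$ be the $(-1)$-surgery on the right-handed trefoil. By Example \ref{ex.tref} and Theorem \ref{thm.surg}, $Z(M')=\tau_5(M')$. By \eqref{eq.RT}, this is a root of unity times a real multiple of $v=2+2\z+2\z^2-\z^4$. No reflection of the cyclic sequence $(2,2,2,0,-1)$ agrees with it up to sign and an additive constant. So $v/\bar v$ is not of the form $\pm\z^j$.

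Thus $Z(M)=\pm\z^jW(M)$. Murakami \cite{Mu} proved that, for $p\ge5$ not dividing $d$,
$$dW(M)\equiv1+6\lambda(M)(\z-1)\pmod{(\z-1)^2}.$$
By Lemma \ref{lem.casson}, $dZ(M)$ satisfies the same congruence. So $\pm\z^j=1$.
\end{proof}

\subsection{Knots}
Put $r(0)=0$ and $r(\mu)=\{\mu\}\bigl(Z(M,K,\mu)-W(M,K,\mu)\bigr)$ for $\mu\ne0$. As the framing varies, $f$ takes every nonzero value modulo $p$, and for these framings $p\nmid d'$. Both $Z$ and $W$ satisfy \eqref{eq.surg}, and $Z(M')=W(M')$. Hence
$$\sum_{s\in\BF_p}\z^{fs/4}\sum_{\mu^2=s}\z^{\eta\mu/2}r(\mu)=0\qquad\text{for all } f\in\BF_p^\times,\ \eta=\pm1 .$$
So the inner sum does not depend on $s$, and it vanishes at $s=0$. Thus $\z^{\eta\mu/2}r(\mu)+\z^{-\eta\mu/2}r(-\mu)=0$ for both signs $\eta$. For $\mu\neq0$ the determinant of this system is $\z^\mu-\z^{-\mu}\ne0$. Therefore $r=0$, which proves Theorem \ref{thm.state}. \qed

\appendix

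\section{Kuperberg's invariant and the Maslov grading}

The Hopf algebra $H$ is generated by $x,\kappa$, with $x^p=0$, $\kappa^p=1$, $\kappa x=\z x\kappa$. The element $\kappa$ is group-like, and $x$ has coproduct $x\otimes\kappa^{-1/2}+\kappa^{1/2}\otimes x$. In the basis $u(y,s)=\kappa^{s/2}x^y\kappa^{s/2}$, the product, antipode and coproduct are
\begin{gather*}
u(y,s)u(y',s')=\z^{(sy'-s'y)/2}u(y+y',s+s'),\qquad \mathsf S\,u(y,s)=(-\z^{-1/2})^yu(y,-s),\\
u(y,s)\longmapsto\sum_{i+j=y}\qb yi\,u(i,s+\tfrac j2)\otimes u(j,s-\tfrac i2).
\end{gather*}

We recall Kuperberg's invariant \cite{Ku} in the conventions of \cite{CC}. A framing of $M$ is represented by a vector field on $\Sigma$, together with twist fronts, which play no role because $H$ is balanced. The field has a zero of index $2$, which we take as $w$, and a saddle $*$ on each curve, which we take as its starting point. Let $\theta_\alpha(c)$ and $\theta_\beta(c)$ be the rotation of the two curves relative to the field, from $*$ to $c$, in full turns. Let $\theta(\alpha_i),\theta(\beta_j)\in\frac12+\BZ$ be the total rotations.

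Up to powers of $\z$, the generalized cointegral $e_\theta$ is $\sum_s\z^{-\theta s}u(p-1,s)$, and the generalized integral $\mu_\theta$ extracts the coefficient of $u(p-1,\theta)$. These are the right ones for $\theta=-\frac12$ and the left ones for $\theta=\frac12$. To compute the invariant, comultiply $e_{\theta(\alpha_i)}$ along each $\alpha_i$. At $c$ apply $\mathsf S$ to the power $2\theta_\alpha(c)-2\theta_\beta(c)+\frac12$, which is even exactly when $\e_c=1$. Then multiply along each $\beta_j$ and apply $\mu_{-\theta(\beta_j)}$.

\begin{proposition}\label{prop.kup}
Kuperberg's invariant equals $dZ(M)$ times a power of $\z$.
\end{proposition}

\begin{proof}
Write the condition imposed by $\mu_{-\theta(\beta_j)}$ on the power of $\kappa$ as a character sum over $r_j\in\BF_p$. Up to a power of $\z$, the invariant is $\sum_\y\wt(\y)\,p^{-g}\sum_{\mathbf s,\mathbf r\in\BF_p^g}\z^\Theta$, summed over the states, where
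$$\Theta=\sum_c\e_cs_cr_c-\sum_i\theta(\alpha_i)s_i+\sum_j\theta(\beta_j)r_j+\sum_c\bigl(\theta_\beta(c)-\theta_\alpha(c)\bigr)y_c .$$
Here, for $c\in\alpha_i$, we put $s_c=s_i+\frac12(y_{>c}-y_{<c})$, where $y_{>c}$ and $y_{<c}$ are the sums of $\y$ after and before $c$ on $\alpha_i$. We define $r_c$ in the same way along $\beta_j$. The matrix $(\alpha_i\cdot\beta_j)$ is invertible modulo $p$. So the inner sum is $p^g\z^{\Theta^*(\y)}$, where the critical value $\Theta^*$ is a quadratic polynomial in $\y$.

Differentiate $\Theta^*$ in the direction $\delta D$. At a critical point we may vary $\mathbf s,\mathbf r$ freely. Let $\phi$ and $\psi$ be the jumps of $D$ along $\alpha$ and $\beta$, and choose $\dot s_i=-\phi(*)$ and $\dot r_j=\psi(*)$. Then $\dot s_c=-\phi(c)$ and $\dot r_c=\psi(c)$, where a jump at $c$ means the average of its values before and after $c$.

Along $\alpha_i$, the mean of the two multiplicities of $D$ beside the curve drops by $\e_c\psi(c)$ at $c$. Summation by parts gives
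$$\sum_{c\in\alpha_i}\e_cs_c\psi(c)=(p-1)D(*)-\sum_{c\in\alpha_i}y_cD(c),$$
where $D(*)$ is that mean at the saddle. The same formula holds for $-\sum_{c\in\beta_j}\e_c\phi(c)r_c$. So the first sum in $\Theta$ has derivative $-2D(\y)-\sum_*D(*)$ modulo $p$.

The other three sums have derivative $\int\phi\,d\theta_\alpha+\int\psi\,d\theta_\beta$, the rotation of the edges of $\partial D$ relative to the field. By the Poincar\'e-Hopf theorem this is $e(D)+\sum_*D(*)-2D(w)$.

The total is $e(D)-2D(\y)-2D(w)$, which by \eqref{eq.gr} is the derivative of $-\gr(-\y)$. Since $p$ is odd, the quadratic polynomial $\Theta^*(\y)+\gr(-\y)$ is constant.
\end{proof}

\section{Powers of a $q$-difference operator}

\begin{lemma}\label{lem.op}
Let $LU=\z^{-1/2}UL$, and suppose that all $U_j=\z^{j/2}U-\z^{-j/2}U^{-1}$ are invertible. Then $\cD=U_0^{-1}(L-L^{-1})$ satisfies
$$(U^p-U^{-p})(L-L^{-1})\,\cD^{p-1}=(L^p-L^{-p})\,U_0 .$$
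\end{lemma}

\begin{proof}
We have $LU_j=U_{j-1}L$. For $0\le r<p$,
$$\cD^r=\sum_{i+j=r}(-1)^j\qb rj\frac{U_{j-i}}{U_{-i}U_{1-i}\cdots U_j}\,L^{i-j}.$$
This is Cooper's formula for the Askey-Wilson operator \cite{Co}. It follows by induction on $r$ from $[i]U_j+[j]U_{-i}=[i+j]U_0$. For $r=p-1$ we have $(-1)^j\qb rj=1$, and each denominator is the central element $U^p-U^{-p}$. Also $U_{j-i}L^{i-j}=L^{i-j}U_0$. So
$$(U^p-U^{-p})\,\cD^{p-1}=(L^{p-1}+L^{p-3}+\dots+L^{1-p})\,U_0 .$$
Multiply on the left by $L-L^{-1}$.
\end{proof}

\end{document}
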